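\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Oo}{\mathcal O}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}
\begin{document}
\title[Subelliptic estimates from diameters of connected sets]
{Subelliptic estimates for special domains from diameters of connected sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the subelliptic estimates of Catlin--Cho and
Khanh--Zampieri for the $\bar\partial$-Neumann problem on regular
coordinate domains $2\re z_{n+1}+|F(z)|^2<0$. A single formula for
Catlin's weights, in which every summand is plurisubharmonic, reduces the
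estimate of index $\frac\gamma2$ to the inequality
$\diam K\lesssim(\diam F(K))^\gamma$ for connected sets $K$. This
inequality follows from Weierstrass preparation. The same argument gives
the index $\frac1{2m}$, $m$ being the multiplicity, for every special
domain, as conjectured by D'Angelo.
\newline
MSC: 32W05, 32T25, 32T27
\end{abstract}
\maketitle

\section{Introduction}
A {\it special domain} in $\C^{n+1}$ is given near the origin by
\begin{equation}
\label{1.1}
r:=2\re z_{n+1}+|F(z)|^2<0,\qquad (z,z_{n+1})\in\C^n\times\C,
\end{equation}
where $F=(f_1,\dots,f_N)$ is holomorphic and $F(0)=0$. Its
{\it multiplicity} is $m=\dim_\C\Oo_n/(f_1,\dots,f_N)$. It is a
{\it regular coordinate domain} if $N\geq n$ and, for each $j\leq n$, the
function $f_j$ depends only on $z_1,\dots,z_j$ and $f_j(0,\dots,0,z_j)$
vanishes at $0$ to a finite order $m_j$. In this case
$m\leq m_1\cdots m_n$, with equality when $N=n$.

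The index $\epsilon$ of a subelliptic estimate at a boundary point is at
most $\frac1D$, where $D$ is the D'Angelo type of the point
(Catlin \cite{C83}). In the other direction, D'Angelo \cite{D93}
conjectured that $\epsilon=\frac1{2m}$ is admissible for special domains.
Catlin and Cho \cite{CC08} obtained $\epsilon=\frac1{2m_1\cdots m_n}$ for
regular coordinate domains by a covering with boxes adapted to the Taylor
coefficients of the $f_j$'s. Khanh and Zampieri \cite{KZ08} (see also
\cite{K10}) shortened the proof and improved the index to a number
$\frac\gamma2$ which records the vanishing orders of $f_j$ in the earlier
variables. Their weights involve the successive derivatives
$\partial_{z_j}^hf_j$, logarithmic corrections and cut-off functions. The
negative terms of the Levi form are then absorbed by an induction with
several cases.

We show that no such analysis of the Levi form is needed. For every
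$w\in\C^N$ the function $r-|F-w|^2$ is pluriharmonic. On $\{r\leq 0\}$ it
is $\gtrsim-\delta$ only where $|F-w|\lesssim\sqrt\delta$. On each
connected component of the latter set we add to
$\delta^{-1}(r-|F-w|^2)$ the normalized squared distance from a point of
that component. We then compose with a convex function and sum over a net
of values $w$. All that has to be known about $F$ is how large the
components are (Proposition~\ref{p2.1}), and this is a question on
polynomials in one variable (Lemma~\ref{l2.3}).

Theorem~\ref{t2.2} obtains in this way the index $\frac1{2m}$ for all
special domains. We have not found this statement in the literature; for
earlier bounds, see \cite{S07,KiZ20}, and for sharp results on a class of
homogeneous domains, see \cite{DM23}. Theorem~\ref{t2.4} obtains the index
of Khanh and Zampieri. Their statements need two corrections, which are
explained, with counterexamples, in Remark~\ref{r2.5}. A typical case,
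taken from \cite{KZ08}, is $N=n$ and
\begin{equation}
\label{1.2}
f_1=z_1^{m_1},\qquad f_j=z_j^{m_j}+z_{j-1}^{l_j},\quad
1\leq l_j\leq m_{j-1},\quad j=2,\dots,n.
\end{equation}
Here Theorem~\ref{t2.4} gives $\epsilon=\frac\gamma2$ with
$\gamma=\min_j\gamma_j$ and
$\gamma_j=\frac{l_2\cdots l_j}{m_1\cdots m_j}$. This is best possible.
Indeed, take $c_1=1$ and $c_j^{m_j}=-c_{j-1}^{l_j}$. The curve
$z_j=c_j\tau^{m\gamma_j}$, $z_{n+1}=0$ vanishes to order $m\gamma$, and
$r=|\tau|^{2m}$ along it, so that $D\geq\frac2\gamma$.

Like \cite{CC08} and \cite{KZ08}, we start from Catlin's criterion
\cite{C87}. Summing convex functions of local weights over a covering is
also Catlin's device \cite{C89}. The idea of combining weights on the
image of a map with weights on its fibers appears, in qualitative form, in
Sibony's theory of $B$-regular sets \cite{Si87}. Weierstrass polynomials
of finite maps were used for special domains by Siu \cite{S07}, and
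sublevel sets of polynomials in one variable by Dall'Ara and Mongodi
\cite{DM23}. Lemma~\ref{l2.3} is a variant of classical estimates of
P\'olya and Cartan.

\section{The subellipticity index of special and regular coordinate domains}
Let $\Omega\subset\C^{n+1}$ be a smoothly bounded pseudoconvex domain
given near $0$ by \eqref{1.1}. An {\it $\epsilon$-subelliptic estimate}
holds at $0$ if
\[
|||v|||_\epsilon^2\lesssim\|\bar\partial v\|^2+\|\bar\partial^*v\|^2+\|v\|^2
\]
for all forms $v$ of degree $(0,k)$, $k\geq1$, which are smooth on
$\bar\Omega$, belong to the domain of $\bar\partial^*$ and are supported
in a fixed neighborhood of $0$. The norm on the left is the tangential
Sobolev norm. Put $S_\delta=\{-\delta<r\leq0\}$. We use Catlin's criterion
in the following form (\cite[Theorem 2.2]{C87}; see also
\cite[\S6]{MV15}).

\smallskip
{\it Suppose that there are a neighborhood $U$ of $0$ and, for all small
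$\delta>0$, uniformly bounded smooth plurisubharmonic functions
$\varphi^\delta$ on $U\cap\bar\Omega$ such that
\begin{equation}
\label{2.1}
\partial\bar\partial\varphi^\delta(u,\bar u)\gtrsim\delta^{-2\epsilon}|u|^2
\quad\text{on $U\cap S_\delta$, for all $u\in\C^{n+1}$.}
\end{equation}
Then an $\epsilon$-subelliptic estimate holds at $0$.}

\smallskip
Throughout, $V$ is a small polydisc centered at $0\in\C^n$, with $F$
holomorphic near $\bar V$. The constants implied by $\lesssim$ may depend
on $F$ and $V$, but not on $\delta$ or on the sets and points under
consideration.

\begin{Pro}
\label{p2.1}
Let $0<\gamma\leq1$ and assume that, for some $C>0$,
\begin{equation}
\label{2.2}
\diam K\leq C\,(\diam F(K))^\gamma\quad\text{for every connected }K\subset V.
\end{equation}
Then an $\epsilon$-subelliptic estimate holds at $0$ with
$\epsilon=\frac\gamma2$.
\end{Pro}

\begin{proof}
Let $U$ be the product of $V$ and a small disc, and let $0<\delta<1$.
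Choose a maximal set $W\subset\C^N$ of points with mutual distances
$\geq\sqrt\delta$. Every point of $\C^N$ is at distance $<\sqrt\delta$
from some point of $W$ and, by comparison of volumes, at distance
$<3\sqrt\delta$ from at most $7^{2N}$ of them.

For $w\in W$ put $V_w=\{z\in V:|F(z)-w|<3\sqrt\delta\}$. By \eqref{2.2},
the connected components of this open set have diameter at most
$\rho:=C(6\sqrt\delta)^\gamma$. Select one point in each component, and
let $a_w(z)$ be the point selected in the component of $z$. Thus $a_w$ is
locally constant and $|z-a_w(z)|\leq\rho$. Fix a smooth function $\theta$
on $\R$ with $\theta=0$ on $(-\infty,-3]$ and $\theta',\theta''>0$ on
$(-3,\infty)$. We define
\begin{equation}
\label{2.3}
\varphi^\delta=\sum_{w\in W}\theta(g_w),\qquad
g_w=\frac{r-|F(z)-w|^2}{\delta}+\frac{|z-a_w(z)|^2}{\rho^2},
\end{equation}
where $\theta(g_w)$ is taken to be $0$ for $z\notin V_w$.

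On $\{r<\delta\}$ we have $g_w\leq2-\delta^{-1}|F-w|^2$. So $\theta(g_w)$
already vanishes where $|F-w|^2\geq5\delta$, and its extension by $0$ is
smooth. Hence $\varphi^\delta$ is smooth on $U\cap\{r<\delta\}$, and there
$0\leq\varphi^\delta\leq7^{2N}\theta(2)$. Next, the function
\[
r-|F-w|^2=2\re\Big(z_{n+1}+\sum_k\bar w_kf_k\Big)-|w|^2
\]
is pluriharmonic. Writing $u=(u',u_{n+1})$, we get for $z\in V_w$
\begin{equation}
\label{2.4}
\partial\bar\partial\big(\theta(g_w)\big)(u,\bar u)
=\theta''(g_w)\,|\partial g_w\cdot u|^2+\theta'(g_w)\,\rho^{-2}|u'|^2\geq0.
\end{equation}
Thus every term of \eqref{2.3} is plurisubharmonic.

At a point of $U\cap S_\delta$, keep only one term, for which
$|F(z)-w|<\sqrt\delta$. Then $-2\leq g_w\leq1$, so $\theta'(g_w)$ and
$\theta''(g_w)$ are bounded below by a positive constant. Moreover
$\delta\,\partial g_w\cdot u=u_{n+1}+O(|u'|)$, because $w$, $dF$ and
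$\delta/\rho$ are bounded. Therefore
\[
\delta^{-\gamma}|u|^2\lesssim
\delta^{2-\gamma}|\partial g_w\cdot u|^2+\delta^{-\gamma}|u'|^2
\lesssim\partial\bar\partial\varphi^\delta(u,\bar u),
\]
which is \eqref{2.1} with $2\epsilon=\gamma$.
\end{proof}

The first application does not require any triangular structure.

\begin{Thm}
\label{t2.2}
If the special domain \eqref{1.1} has finite multiplicity $m$, then an
$\epsilon$-subelliptic estimate holds at $0$ with $\epsilon=\frac1{2m}$.
\end{Thm}

\begin{proof}
Let $e_1=1,e_2,\dots,e_m\in\Oo_n$ represent a basis of
$\Oo_n/(f_1,\dots,f_N)$. The preparation theorem, in its form for finite
maps \cite[Chapter III]{M66}, says that every germ in $\Oo_n$ can be
written as $\sum_k(b_k\circ F)e_k$ with $b_k\in\Oo_N$. Hence the column
$e=(e_k)$ satisfies $z_je=A_j(F(z))e$ for some $m\times m$ matrix $A_j$
with entries in $\Oo_N$. As $e$ never vanishes, the polynomial
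$P_j(w;t)=\det(tI-A_j(w))$, monic of degree $m$ in $t$, satisfies
$P_j(F(z);z_j)=0$.

Let $V$ be small, $K\subset V$ connected and $a\in K$. For all $z\in K$,
\[
|P_j(F(a);z_j)|=|P_j(F(a);z_j)-P_j(F(z);z_j)|\lesssim\diam F(K).
\]
By Lemma~\ref{l2.3} below, the projection of $K$ to the $z_j$-axis has
diameter $\lesssim(\diam F(K))^{1/m}$. This is true for each $j$, so
\eqref{2.2} holds with $\gamma=\frac1m$.
\end{proof}

Here is the lemma. Its second inequality will give the improved index.

\begin{Lem}
\label{l2.3}
Let $p$ be a monic polynomial of degree $m\geq1$, and let $|p|\leq M$ on a
connected set $E\subset\C$ of diameter $d$. Then, with $C_m=(16m+1)^m$,
\[
d^m\leq C_mM\qquad\text{and}\qquad d\,|p'(a)|\leq C_mM\quad
\text{for every }a\in E.
\]
\end{Lem}

\begin{proof}
We may assume $d>0$. Fix $a\in E$ and let $t_1,\dots,t_m$ be the roots of
$p$. Since $E$ is connected, $|t-a|$ takes on $E$ every value in
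$[0,\frac d2)$. The intervals of radius $\frac d{8m}$ centered at the
numbers $|t_k-a|$ have total length $\frac d4$, so one of these values
avoids all of them. The corresponding $t\in E$ satisfies
$|t-t_k|\geq\frac d{8m}$ for all $k$. Hence
$d+|a-t_k|\leq2d+|t-t_k|\leq(16m+1)|t-t_k|$, and
\[
\prod_k\big(d+|a-t_k|\big)\leq C_m|p(t)|\leq C_mM.
\]
The product is at least $d^m$, and also at least
$d\sum_k\prod_{l\neq k}|a-t_l|\geq d\,|p'(a)|$.
\end{proof}

We turn to regular coordinate domains. Call an index $j\leq n$ {\it pure}
if $\partial_{z_j}f_j$ is divisible by $z_j^{m_j-1}$, that is, if no
monomial of $f_j$ contains $z_j$ with an exponent between $1$ and $m_j-1$.
The quotient is then a unit, as one sees on the $z_j$-axis. The index $1$
is always pure. The next proof uses only Proposition~\ref{p2.1},
Lemma~\ref{l2.3} and the classical Weierstrass theorem.

\begin{Thm}
\label{t2.4}
Let $\Omega$ be a regular coordinate domain. For $i<j\leq n$, let $l_j^i$
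be integers with $1\leq l_j^i\leq m_i$ such that
\begin{equation}
\label{2.5}
\partial_{z_i}f_j\ \text{ is divisible by }\ z_i^{l_j^i-1},
\end{equation}
and with $l_j^i=1$ whenever $i$ is not pure. Define
\[
\gamma_1=\frac1{m_1},\qquad
\gamma_j=\min_{i<j}\frac{l_j^i}{m_j}\gamma_i,\qquad
\gamma=\min_{j\leq n}\gamma_j.
\]
Then an $\epsilon$-subelliptic estimate holds at $0$ with
$\epsilon=\frac\gamma2$.
\end{Thm}

\begin{proof}
By Weierstrass preparation, $f_j(z)-w$ is a unit times a monic polynomial
of degree $m_j$ in $z_j$, with coefficients holomorphic in
$(z_1,\dots,z_{j-1},w)$. Take $V$ so small that these factorizations hold
for $z\in V$ and $w\in f_j(V)$, with units bounded above and below, and
that $\diam F(V)\leq1$.

Let $K\subset V$ be connected and let $E_j$ be its projection to the
$z_j$-axis. Put $\sigma=\diam F(K)$, $d_j=\diam E_j$ and
$R_j=\sup_K|z_j|$. We prove by induction on $j$ that
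\begin{equation}
\label{2.6}
d_jR_j^{s-1}\lesssim\sigma^{s\gamma_j}\quad
\text{for $s=1$, and for $1\leq s\leq m_j$ if $j$ is pure.}
\end{equation}
The case $s=1$ gives \eqref{2.2}, and so the theorem.

Fix $a\in K$ and put $q(t)=f_j(a_1,\dots,a_{j-1},t)-f_j(a)$. For
$z\in K$, the segment from $(a_1,\dots,a_{j-1},z_j)$ to $(z_1,\dots,z_j)$
has its $i$-th coordinate bounded by $R_i$. Integrating $df_j$ along it
and using \eqref{2.5}, we find
\[
|q(z_j)|\lesssim|f_j(z)-f_j(a)|+\sum_{i<j}d_iR_i^{l_j^i-1}
\lesssim\sigma+\sum_{i<j}\sigma^{l_j^i\gamma_i}
\lesssim\sigma^{m_j\gamma_j}.
\]
The second step is the inductive hypothesis; the sums are empty for $j=1$.
The third uses $m_j\gamma_j\leq l_j^i\gamma_i$ and
$m_j\gamma_j\leq m_1\gamma_1=1$. Now $q$ is a unit times a monic
polynomial $p$ of degree $m_j$. Since $q(a_j)=0$, the number $|p'(a_j)|$
is comparable to $|q'(a_j)|=|\partial_{z_j}f_j(a)|$. Lemma~\ref{l2.3},
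applied on $E_j$, gives
\begin{equation}
\label{2.7}
d_j^{m_j}\lesssim\sigma^{m_j\gamma_j},\qquad
d_j\,|\partial_{z_j}f_j(a)|\lesssim\sigma^{m_j\gamma_j}.
\end{equation}
The first inequality is \eqref{2.6} for $s=1$. If $j$ is pure, then
$|\partial_{z_j}f_j(a)|\gtrsim|a_j|^{m_j-1}$, and the supremum of the
second over $a\in K$ is \eqref{2.6} for $s=m_j$. The intermediate cases
are weighted geometric means of these two.
\end{proof}

\begin{Rem}
\label{r2.5}
We compare Theorem~\ref{t2.4} with the three theorems of \cite{KZ08}. The
choice $l_j^i=1$ is always allowed and gives
$\gamma=\frac1{m_1\cdots m_n}$. This is the theorem of Catlin and Cho,
which is Theorem 2.1 there. The case in which all indices are pure is
their Theorem 2.2. Their Theorem 2.3 treats the general case by replacing
$l_j^i$ with $1$ when $j$ is not pure. Theorem~\ref{t2.4} contains it,
unless $l_j^i>1$ for some pair with $j$ pure and $i$ not pure. The
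differences between the statements are forced by the bound
$\epsilon\leq\frac1D$, which applies at all boundary points near $0$.

(a) The index is written in \cite{KZ08} with $\gamma_n$ in place of
$\min_j\gamma_j$. The minimum is needed. For $F=(z_1^3,z_2^2+z_1^3)$ and
$l_2^1=3$ we have $\gamma_2=\frac12$, but the $z_1$-axis has order of
contact $6$, so $\epsilon\leq\frac16$.

(b) For the excluded pairs, Theorem 2.3 of \cite{KZ08} is false in
general, even with the minimum. Let
\[
F=\big(z_1,\ (z_2-z_1)^2,\ z_3^2+z_2^2+z_1\big).
\]
The index $3$ is pure, the index $2$ is not, and $l_3^2=2$. The recursion
of that theorem gives $\gamma_1=1$ and $\gamma_2=\gamma_3=\frac12$, hence
$\epsilon=\frac14$. However, for small $a>0$, both $f_1$ and $f_3$ are
constant on the curve $\tau\mapsto(a,\sqrt{a^2-\tau^2},\tau)$. With a
suitable constant value of $z_{n+1}$, we have on this curve
$r=|f_2|^2\simeq|\tau|^8$. So $\epsilon\leq\frac18$, which is exactly the
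index given by Theorem~\ref{t2.4}.

(c) Condition \eqref{2.5} is the sense in which the vanishing orders
$l_j^i$ enter the proof in \cite{KZ08}. It is not enough that
$f_j-z_j^{m_j}$ lie in the ideal generated by the $z_i^{l_j^i}$. For
$F=(z_1,z_2^2,z_3^2+z_1z_2)$ that reading would give $\epsilon=\frac14$,
while the curves $\tau\mapsto(a,-\tau^2/a,\tau)$ show as in (b) that
$\epsilon\leq\frac18$.
\end{Rem}

\begin{Exa}
The last example of \cite{KZ08} asserts $\epsilon=\frac1{64}$ for
\[
F=\big(z_1^6,\ z_2^4-z_1z_2,\ z_3^4-z_2^3+z_1\big).
\]
It involves an excluded pair, but the assertion is true and follows from
the same argument. We keep the notation of the last proof, with
$\sigma>0$. The first two steps give, for all $a\in K$,
\[
d_1\lesssim\sigma^{1/6},\qquad d_1|a_1|^5\lesssim\sigma,\qquad
d_2^4+d_2|4a_2^3-a_1|\lesssim\sigma+d_1\lesssim\sigma^{1/6}.
\]
Put $x=|a_2|\leq1$. We claim that $d_2x^2\lesssim\sigma^{1/8}$. This is
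clear if $x\leq\sigma^{1/24}$, so let $x>\sigma^{1/24}$. If
$|a_1|\leq3x^3$, then $d_2x^3\lesssim\sigma^{1/6}$ and the claim follows.
Otherwise $\sigma+d_1\lesssim\sigma x^{-15}$, so that
$d_2x^2\lesssim\sigma^{1/4}x^{-7/4}\leq\sigma^{1/8}$. The third step now
gives $d_3^4\lesssim\sigma+d_1+d_2R_2^2\lesssim\sigma^{1/8}$. Thus
\eqref{2.2} holds with $\gamma=\frac1{32}$.
\end{Exa}

\end{document}
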